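\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\F{{\mathbb F}} \def\N{{\mathbb N}} \def\Z{{\mathbb Z}} \def\PP{{\mathbb P}}
\def\cC{{\mathcal C}} \def\cD{{\mathcal D}} \def\cG{{\mathcal G}} \def\cH{{\mathcal H}}
\def\cM{{\mathcal M}} \def\cP{{\mathcal P}} \def\cR{{\mathcal R}}
\def\bff{{\mathbf f}}
\def\cc{\curvearrowright}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Orbit factors of Bernoulli shifts over a free group are not all orbit equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
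Ornstein's factor theorem and inverse limit theorem are shown to fail for free groups even up to orbit equivalence. Every non-abelian free group of finite rank has an essentially free mixing action that is an orbit factor of a Bernoulli shift, is an inverse limit of Bernoulli shifts and has completely positive Rokhlin entropy, but is not stably orbit-equivalent to a Bernoulli shift over any group. This settles three cases of a problem of Bowen. Such actions form continuum many stable orbit equivalence classes and cannot be classified by countable structures.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\G \cc (X,\mu)$ and $\La \cc (Y,\nu)$ be probability-measure-preserving (pmp) actions of countable groups on standard probability spaces. They are called {\bf orbit-equivalent} (OE) when some isomorphism of measure spaces carries almost every $\G$-orbit onto a $\La$-orbit. They are {\bf stably orbit-equivalent} (SOE) when this is true after both orbit relations are restricted to sets of positive measure and the measures are renormalized. We call $X$ an {\bf orbit factor} of $Y$ if some measure-preserving map $Y\to X$ sends almost every $\La$-orbit bijectively onto a $\G$-orbit. A {\bf Bernoulli shift} over $\G$ is the action $(gx)_h=x_{hg}$ on a product space $(K,\kappa)^\G$, where $\kappa$ is not a point mass.

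Ornstein proved that the class of Bernoulli shifts over $\Z$ is closed under non-trivial factors and under inverse limits \cite{Or}. For rigid groups the factor theorem fails even up to OE. Popa showed that if $\G$ is infinite with property (T) and $K$ is a non-trivial compact abelian group, then the quotient $K^\G/K$ is not OE to a Bernoulli shift over $\G$ \cite{Po}.

For a non-abelian free group $\F$ the evidence has pointed the other way. Bowen proved that the Bernoulli shifts over $\F$ lie in a single OE class \cite{Bo11}, and that this class contains every properly ergodic Markov chain with countably many states \cite{Bo17}. It also contains Popa's quotients \cite{MRV}. The group $\F$ does have continuum many OE classes of free ergodic actions \cite{GP}. However, the standard obstructions to being OE to a Bernoulli shift, such as rigidity, weak compactness and failure of the Haagerup property, cannot occur in an orbit factor of one (see \cite[\S 1.1]{Bo17}).

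Bowen asked for a characterization of the relations that are SOE to a Bernoulli shift over $\F$, and gave a list of test cases \cite[\S 1.1, item 1]{Bo17}. Three of them are orbit factors of Bernoulli shifts, inverse limits of Bernoulli shifts, and actions with completely positive Rokhlin entropy. Our main result gives a negative answer in all three cases with one example.

\begin{thm}\label{thm:main}
For every free group $\F$ of finite rank at least two there are an essentially free mixing pmp action $\F\cc X$ and a properly ergodic countable-state Markov chain $\F \cc Z$ such that:
\begin{enumerate}
\item $X\times Z$ is OE to a Bernoulli shift over $\F$, and so $X$ is an orbit factor of every Bernoulli shift over $\F$;
\item $X$ is an inverse limit of Bernoulli shifts with finite base spaces;
\item $X$ has completely positive Rokhlin entropy;
\item $X$ is not SOE to a Bernoulli shift over any countable group.
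\end{enumerate}
\end{thm}

\begin{remark}
Item (2) means that the sigma-algebra of $X$ is generated by an increasing sequence of factors, each conjugate to a Bernoulli shift. The {\bf Rokhlin entropy} of an ergodic action is the infimum of the Shannon entropies of its countable generating partitions. Item (3) means that it is positive for every non-trivial factor of $X$.
\end{remark}

Over $\Z$, a single number classifies the factors of Bernoulli shifts. Nothing of the kind holds here.

\begin{thm}\label{thm:many}
The actions $X$ as in Theorem \ref{thm:main} represent continuum many SOE classes, even if one allows only actions by automorphisms of compact abelian groups. The class of all such $X$ cannot be classified by countable structures, either up to OE or up to SOE.
\end{thm}

The second sentence is made precise in \S\ref{sec:proof}. There is also a consequence for von Neumann algebras.

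\begin{cor}\label{cor:vn}
The $\mathrm{II}_1$ factor $M=L(\Z\wr\F)$ has continuum many pairwise non-stably-isomorphic subfactors, each generated by an increasing sequence of subfactors isomorphic to $M$.
\end{cor}

\subsection{Questions and comments}

\begin{enumerate}
\item By Theorem \ref{thm:main}, the Bernoulli orbit relation cannot be characterized by properties that all pass to orbit factors. Nor can it be characterized by properties that all pass to inverse limits.

\item Bowen's list also includes factors in the ordinary sense. Is every essentially free factor of the {\em action} $\F\cc[0,1]^\F$ OE to a Bernoulli shift? This paper does not decide that. Our $X$ is a direct factor of an action that is OE to a Bernoulli shift, but it is not a factor of the shift itself (Remark \ref{rem:more}).

\item The proof produces a group shift of finite type that becomes Bernoulli relative to an independent Markov chain, although it is not even weakly contained in a Bernoulli shift (Remark \ref{rem:shared}). Which processes on a tree become Bernoulli relative to some independent Markov chain?

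\item Which actions of $\F$ are orbit factors of a Bernoulli shift? In particular, is this true of every inverse limit of Bernoulli shifts?
\end{enumerate}

\subsection{Remarks on the proof}

A point of $X$ consists of configurations $v,x_0,x_1,\ldots,y_0,y_1,\ldots$ in $(\Z/2\Z)^\F$ that satisfy the parity checks
$$x_n = p_0x_{n+1}+p_1y_n+p_2\hat f_n(v)\qquad (n\ge 0).$$
Here $p_0,p_1,p_2$ are fixed convolution operators and the $\hat f_n$ run through a large family of equivariant maps. The proof plays two properties of these equations against each other.

First, the map $(\varphi_0,\varphi_1,\varphi_2)\mapsto\sum p_i\varphi_i$ expands distances between processes defined on a Bernoulli shift (\S\ref{sec:expansion}). Hence a deformation that moves $x_0$ only slightly moves all the $\hat f_n(v)$ only slightly, uniformly in $n$. An orbit equivalence with a Bernoulli shift would supply a deformation violating this (\S\ref{sec:rigidity}). Second, a suitable Markov chain assigns to each equation a height and a pivot variable in such a way that the system becomes triangular (\S\ref{sec:markov}). Relative to this chain $X$ is Bernoulli, and Bowen's theorem on Markov chains then gives item (1).

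Several ingredients come from elsewhere. The entropy inequality in \S\ref{sec:entropy} is a form of the edge-vertex inequality \cite{Bo10b,BS,Ra}, proved by the method of Cs\'oka, Harangi and Vir\'ag \cite{CHV}; see \cite{CMP,Fr} for related results on sparse sets. Section \ref{sec:expansion} combines the unique-neighbor count for expander codes \cite{SS} with the interpolation argument of Gamarnik and Sudan \cite{GS}. The Markov chain is modeled on spatial coupling in coding theory \cite{KRU,HMU}. Austin, Bowen and Shriver used parity-check codes to build counterexamples in the conjugacy theory \cite{ABS}. Section \ref{sec:rigidity} follows the pattern of Popa's deformation/rigidity and separability arguments \cite{GP,Io}, with expansion in place of relative property (T), and turbulence is used as in \cite{IKT}. Finally, we recall an announcement by Bowen and Tucker-Drob, for which we have no written reference, that the weak equivalence class of a free strongly ergodic action contains continuum many OE classes. That statement is not used here and does not address orbit factors.

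\section{Preliminaries}

\subsection{Notation}

Throughout, $\F$ is free on a finite set $S$ containing two distinct elements $a,b$. Its identity is $e$. We write $\N=\{0,1,\ldots\}$ and $\Z_2=\Z/2\Z$, and logarithms are natural. Let $V=\Z_2^\F$, with Haar measure and the shift action. Null sets are ignored when this is harmless.

For $i\in\{0,1,2\}$ and $1\le j\le 10$ put
$$h_{ij}=b^{10i+j}\,a\,b^{-(10i+j)}.$$
The set $\cH$ of these thirty elements freely generates a subgroup of $\F$. Define $p_i:V\to V$ by
$$(p_iw)_g=w_g+\sum_{j=1}^{10}w_{h_{ij}^{-1}g}.$$
These are continuous homomorphisms that commute with the shift.

Let $\F\cc(\Omega,\mu)$ be a pmp action and let $\varphi:\Omega\to\Z_2$ be measurable. Define the equivariant map $\hat\varphi:\Omega\to V$ by $\hat\varphi(\omega)_g=\varphi(g\omega)$. Also set
$$(p_i\varphi)(\omega)=\varphi(\omega)+\sum_{j=1}^{10}\varphi(h_{ij}^{-1}\omega),$$
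so that $\widehat{p_i\varphi}=p_i\hat\varphi$. Finally let
$$|\varphi|=\mu(\varphi\ne0),\qquad \|\varphi\|=\min\{|\varphi|,1-|\varphi|\}.$$
Thus $\|\varphi\|$ is the distance from $\varphi$ to the constants. Both $|\cdot|$ and $\|\cdot\|$ satisfy the triangle inequality. We fix
$$\delta=\exp(-64),\qquad \eps=\delta/2.$$

\subsection{Markov chains}\label{sec:mc}

Let $A$ be a countable set with a fully supported probability measure, and for each $s\in S$ let $P_s$ be a transition matrix on $A$ preserving this measure. There is a unique invariant Markov measure on $A^\F$ under which $(z_{s^n})_{n\in\Z}$ is the stationary chain with matrix $P_s$, for every $s\in S$ \cite[Lemma 3.3]{Bo17}. By invariance, each pair $(z_g,z_{sg})$ is distributed as one step of that chain. If some $P_s$ is irreducible and aperiodic and $|A|>1$, then the action is {\bf properly ergodic}: it is ergodic and has no conull orbit \cite[Lemma 3.2]{Bo17}.

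\begin{thm}[Bowen \cite{Bo11}, {\cite[Theorem 1.1]{Bo17}}]\label{thm:bowen}
The Bernoulli shifts over $\F$ and the properly ergodic countable-state Markov chains over $\F$ all belong to one OE class.
\end{thm}

We also use the following standard fact. If two essentially free actions $Y,Y'$ of $\F$ are OE, then so are $Y\times K^\F$ and $Y'\times K^\F$ for any base space $K$. Indeed, a point of $Y\times K^\F$ amounts to a point of $Y$ together with independent $K$-labels on its orbit, and this description involves only the orbit relation.

\subsection{Noise}\label{sec:noise}

Let $K$ be a standard probability space and $J$ a countable set. Let $w,w'\in K^J$ and $u\in[0,1]^J$ be independent, each with the product law. For $t\in[0,1]$, define $N_t=N_t(w,w',u)\in K^J$ to have $j$-th coordinate $w'_j$ if $u_j<t$ and $w_j$ otherwise. Each $N_t$ has the law of $w$, and almost surely $N_0=w$ and $N_1=w'$. For every countable-valued measurable function $\theta$ on $K^J$,
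\begin{equation}\label{eqn:cont}
\PP\big(\theta(N_t)\ne\theta(N_{t'})\big)\to0\quad\text{as }|t-t'|\to0.
\end{equation}
This is clear when $\theta$ depends on finitely many coordinates, and follows in general by approximation.

If $K=\Z_2$ is uniform, the hypercontractive inequality \cite[Chapter 9]{OD} gives, for measurable $A,B\subset\Z_2^J$,
\begin{equation}\label{eqn:hyper}
\PP(w\in A,\ N_t\in B)\le\big(\PP(w\in A)\,\PP(w\in B)\big)^{1/(2-t)}.
\end{equation}

\section{An entropy inequality}\label{sec:entropy}

This section proves one inequality and draws two consequences from it: a criterion for completely positive entropy, and a bound on the number of edges inside a sparse set.

Let $\G$ be a free group with finite basis $T$, let $\G\cc Y$ be a pmp action, and let $\G$ act diagonally on $Y\times(\Z_2^\N)^\G$. For $j\in\G\times\N$, let $\xi_j$ be the corresponding bit. Free groups are orderable, so we can fix a right-invariant total order on $\G$. Order $\G\times\N$ lexicographically, and let $\cP_j$ be the sigma-algebra generated by $Y$ and the bits $\xi_{j'}$ with $j'<j$. For a random variable or sub-sigma-algebra $\beta$, put
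$$I_j(\beta)=I(\beta;\xi_j\mid\cP_j)=\log2-H(\xi_j\mid\beta,\cP_j),\qquad \Theta(\beta)=\sum_{k\in\N}I_{(e,k)}(\beta).$$
Here $H$ is Shannon entropy and $I$ is mutual information. Both quantities are monotone in $\beta$. By martingale convergence they are continuous along increasing sequences of sigma-algebras.

\begin{lem}\label{lem:entropy}
Every countable-valued $\beta$ with $H(\beta)<\infty$ satisfies
\begin{gather}
H(\beta\mid Y)=\sum_{g\in\G}\Theta(\beta\circ g),\label{eqn:chain}\\
H(\beta\mid Y)-\sum_{s\in T}I(\beta;\beta\circ s\mid Y)\ge\Theta(\beta).\label{eqn:edge}
\end{gather}
\end{lem}

\begin{proof}
For any indices $j_1<\cdots<j_n$,
$$I(\beta;\xi_{j_1},\ldots,\xi_{j_n}\mid Y)=\sum_{m=1}^n\Big(\log2-H(\xi_{j_m}\mid\beta,\xi_{j_1},\ldots,\xi_{j_{m-1}},Y)\Big)\le\sum_{m=1}^nI_{j_m}(\beta).$$
Also $I_{j_m}(\beta)=H(\beta\mid\cP_{j_m})-H(\beta\mid\cP_{j_m},\xi_{j_m})$. Since $\cP_{j_{m+1}}$ contains $\cP_{j_m}$ and makes $\xi_{j_m}$ measurable, the last sum is at most $H(\beta\mid Y)$. As the indices exhaust $\G\times\N$, the left side tends to $H(\beta\mid Y)$. Hence $H(\beta\mid Y)=\sum_jI_j(\beta)$. Invariance of the order gives $I_{(g^{-1},k)}(\beta)=I_{(e,k)}(\beta\circ g)$, which proves (\ref{eqn:chain}).

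Write $\theta(g)=\Theta(\beta\circ g)$. Applying (\ref{eqn:chain}) to the pair $(\beta,\beta\circ s)$ and using monotonicity, we get
$$H(\beta,\beta\circ s\mid Y)\ge\sum_g\max\{\theta(g),\theta(sg)\}.$$
Therefore
$$\sum_{s\in T}I(\beta;\beta\circ s\mid Y)\le\sum_{s\in T}\sum_{g\in\G}\min\{\theta(g),\theta(sg)\}.$$
The pairs $\{g,sg\}$ are the edges of a tree on $\G$. Assigning to each edge its endpoint farther from $e$ is a bijection onto $\G\setminus\{e\}$. So the right side is at most $\sum_{g\ne e}\theta(g)=H(\beta\mid Y)-\Theta(\beta)$.
\end{proof}

\begin{lem}\label{lem:cpe}
Let $X$ and $Y$ be pmp actions of $\F$, with $X$ ergodic. Suppose $X\times Y$ is conjugate to $(\Z_2^\N)^\F\times Y$ by a map that fixes the $Y$-coordinate. Then $X$ has completely positive Rokhlin entropy.
\end{lem}

\begin{proof}
Identify the two products. Let $\cG$ be a non-trivial invariant sub-sigma-algebra of $X$. It is independent of $Y$. Applying (\ref{eqn:chain}) to a non-constant two-valued $\cG$-measurable function shows that $\Theta(\cG)>0$. We show that $H(\beta)\ge\Theta(\cG)$ for every finite-entropy $\beta$ whose translates generate $\cG$.

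Consider Bowen's functional $F(\beta)=H(\beta)-\sum_{s\in S}I(\beta;\beta\circ s)$ from \cite{Bo10a}. For $t\in S\cup S^{-1}$ it can be written as
$$F(\beta)=H(\beta\circ t\mid\beta)-\sum_{s\in S\setminus\{t,t^{-1}\}}I(\beta;\beta\circ s).$$
Replacing $\beta$ by $(\beta,\beta\circ t)$ does not increase the first term and does not decrease the sum. So it does not increase $F$. Repeat this replacement, with $t$ cycling through $S\cup S^{-1}$. The result is a sequence $\beta_n$ increasing to $\cG$. By (\ref{eqn:edge}) and the independence of $\cG$ from $Y$,
$$H(\beta)\ge F(\beta)\ge F(\beta_n)\ge\Theta(\beta_n)\to\Theta(\cG).\qedhere$$
\end{proof}

\begin{lem}\label{lem:sparse}
Let $D$ be a measurable subset of a Bernoulli shift $\F\cc(\Omega,\mu)$ with $\mu(D)\le\exp(-62)$. Then
$$\sum_{h\in\cH}\mu(D\cap hD)\le\tfrac32\mu(D).$$
\end{lem}

\begin{proof}
Let $\rho=\mu(D)$, which we may assume is positive, and let $\beta=1_D$. The restriction of the action to $\G=\langle\cH\rangle$ is a Bernoulli shift over $\G$, hence a factor of $(\Z_2^\N)^\G$. So (\ref{eqn:edge}), with $Y$ a point, gives
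$$\sum_{h\in\cH}I(\beta;\beta\circ h)\le H(\beta)\le\rho\log(1/\rho)+\rho.$$
The relative entropy of a law $P$ with respect to a law $Q$ is at least $\int\psi\,dP-\log\int\exp(\psi)\,dQ$ for any bounded $\psi$. Let $P$ be the law of $(\beta,\beta\circ h)$, let $Q$ be the product of its marginals, and let $\psi=\log(1/\rho)1_{\{(1,1)\}}$. Then
$$I(\beta;\beta\circ h)\ge\mu(D\cap hD)\log(1/\rho)-\rho.$$
Hence $\sum_h\mu(D\cap hD)\le\rho+31\rho/\log(1/\rho)\le\frac32\rho$.
\end{proof}

\section{Expansion of the parity checks}\label{sec:expansion}

\begin{defn}
A pmp action $\F\cc\Omega$ is {\bf expanding} if all measurable $\varphi_0,\varphi_1,\varphi_2:\Omega\to\Z_2$ satisfy
\begin{equation}\label{eqn:expand}
\|p_0\varphi_0+p_1\varphi_1+p_2\varphi_2\|\ge2\min\big\{\delta,\ \|\varphi_0\|+\|\varphi_1\|+\|\varphi_2\|\big\}.
\end{equation}
\end{defn}

\begin{prop}\label{prop:expand}
Every factor of an inverse limit of Bernoulli shifts over $\F$ is expanding.
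\end{prop}

\begin{proof}
The property clearly passes to factors. It passes to inverse limits because both sides of (\ref{eqn:expand}) are continuous in the $\varphi_i$. So it is enough to treat Bernoulli shifts. We begin with functions of small support.

\medskip
\noindent{\bf Claim 1}. On any Bernoulli shift, if $\sigma:=\sum_i|\varphi_i|\le\delta$, then $|\sum_ip_i\varphi_i|\ge4\sigma$.

\begin{proof}
Let $A_i=\{\varphi_i\ne0\}$ and $A=\bigcup_iA_i$. The integer-valued function $m=\sum_{i,j}1_{h_{ij}A_i}$ has integral $10\sigma$. Let $B=\{m\ge2\}\setminus A$ and $D=A\cup B$. Then $\mu(D)\le6\sigma\le\exp(-62)$. By Lemma \ref{lem:sparse},
$$2\mu(B)\le\int_Dm\,d\mu\le\sum_{h\in\cH}\mu(D\cap hD)\le\tfrac32\big(\mu(A)+\mu(B)\big).$$
So $\mu(B)\le3\mu(A)$, and then $\int_Dm\,d\mu\le6\sigma$. Outside $D$, every $\varphi_i$ vanishes and $m\le1$. There $\sum_ip_i\varphi_i$ is non-zero exactly where $m=1$, which is a set of measure at least $10\sigma-6\sigma$.
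\end{proof}

Now let $\varphi_0,\varphi_1,\varphi_2$ be arbitrary functions on $K^\F$ and put $\psi=\sum_ip_i\varphi_i$. We may assume $\|\psi\|<2\delta$. The noise maps $N_t$ are factor maps from the Bernoulli shift $(K\times K\times[0,1])^\F$ to $K^\F$. Define
$$\varphi_i^t=\varphi_i\circ N_0+\varphi_i\circ N_t,\qquad\sigma(t)=\sum_i|\varphi_i^t|.$$
Then
$$\Big|\sum_ip_i\varphi_i^t\Big|=|\psi\circ N_0+\psi\circ N_t|\le2\|\psi\|.$$
By Claim 1, $\sigma(t)\le\delta$ implies $\sigma(t)\le\|\psi\|/2<\delta$. The function $\sigma$ is continuous by (\ref{eqn:cont}) and vanishes at $0$. So it never reaches $\delta$, and $\sigma(1)\le\|\psi\|/2$. Since $N_0$ and $N_1$ are independent,
$$\sigma(1)=\sum_i2|\varphi_i|\big(1-|\varphi_i|\big)\ge\sum_i\|\varphi_i\|.$$
This proves (\ref{eqn:expand}).
\end{proof}

Because of the factor 2 in (\ref{eqn:expand}), errors do not accumulate along a chain of equations.

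\begin{lem}\label{lem:lock}
Let $\F\cc\Omega$ be expanding. Suppose that $\alpha_n,\beta_n,\gamma_n:\Omega\to\Z_2$ are measurable, that $\|\alpha_0\|\le\eps$, and that
$$|\alpha_n+p_0\alpha_{n+1}+p_1\beta_n+p_2\gamma_n|\le\eps\quad\text{for all }n\in\N.$$
Then $\|\gamma_n\|\le\eps$ for all $n$.
\end{lem}

\begin{proof}
If $\|\alpha_n\|\le\eps$, then $\|p_0\alpha_{n+1}+p_1\beta_n+p_2\gamma_n\|\le2\eps<2\delta$. By (\ref{eqn:expand}),
$$\|\alpha_{n+1}\|+\|\beta_n\|+\|\gamma_n\|\le\eps.$$
The lemma follows by induction.
\end{proof}

\section{Solving the parity checks with a Markov chain}\label{sec:markov}

\begin{prop}\label{prop:markov}
There are a properly ergodic countable-state Markov chain $\F\cc Z$ and an equivariant Borel map $z\mapsto c_z$ from $Z$ to $\{0,1\}^\F$ with the following property. Define $r_z:V^2\to V$ by
$$r_z(w^0,w^1)_g=w_g^{1-c_z(g)}.$$
Then for a.e. $z$ the continuous homomorphism
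$$\Psi_z:V^2\to V^2,\qquad\Psi_z(w^0,w^1)=\big(p_0w^0+p_1w^1,\ r_z(w^0,w^1)\big)$$
is bijective. In particular, $(w^0,w^1)\mapsto p_0w^0+p_1w^1$ maps $V^2$ onto $V$.
\end{prop}

\begin{proof}
Let $A=\N\times\{0,1\}$ with the measure $\lambda(\ell,c)=2^{-\ell-2}$. We call $\ell$ the height and $c$ the color. For $i\in\{0,1\}$, let $Q_i$ be the transition matrix
$$(\ell,c)\longmapsto\begin{cases}(\ell+1,c')&\text{if }c=i,\\ (0,c')&\text{if }c\ne i,\end{cases}$$
where $c'$ is a uniformly random color. After one step from $\lambda$, the state $(\ell+1,c')$ has mass $\lambda(\ell,i)/2=2^{-\ell-3}$ and the state $(0,c')$ has mass $1/4$. So $Q_i$ preserves $\lambda$.

The chain $Z$ has state space $A^{20}$, stationary measure $\lambda^{20}$, and the following transitions.
\begin{itemize}
\item Under $P_a$ the coordinates move independently, and coordinate $10i+j$ moves according to $Q_i$ (for $i\in\{0,1\}$ and $1\le j\le10$).
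\item Under $P_b$ the state $(\zeta^1,\ldots,\zeta^{20})$ moves to $(\zeta^2,\ldots,\zeta^{20},\zeta)$, where $\zeta$ is a fresh sample from $\lambda$.
\item For any other $s\in S$, the next state is a fresh sample from $\lambda^{20}$.
\end{itemize}
These matrices are irreducible and aperiodic, so $Z$ is properly ergodic.

Given $z\in Z$, define $(\ell_z(g),c_z(g))$ to be the first coordinate of $z_{b^{-1}g}$. This definition is equivariant.

\medskip
\noindent{\bf Claim 1}. For a.e. $z$, if $c_z(g)=i$ then $\ell_z(h_{ij}g)=\ell_z(g)+1$ for all $1\le j\le10$.

\begin{proof}
By the rule for $P_b$, the $k$-th coordinate of $z_{g'}$ is almost surely the first coordinate of $z_{b^{k-1}g'}$. So it is the height and color of $b^kg'$. Take $k=10i+j$ and $g'=b^{-k}g$. Then the $k$-th coordinate of $z_{g'}$ is the height and color of $g$, while that of $z_{ag'}$ is the height and color of $b^kab^{-k}g=h_{ij}g$. By the rule for $P_a$, these form one step of $Q_i$.
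\end{proof}

Fix $z$ as in Claim 1. Describe a pair $(w^0,w^1)$ by its {\em pivots} $t_g=w_g^{c_z(g)}$ and its {\em free variables} $r_g=w_g^{1-c_z(g)}$. The equation $p_0w^0+p_1w^1=u$ then reads
\begin{equation}\label{eqn:triangular}
t_g=u_g+r_g+\sum_{i=0}^1\sum_{j=1}^{10}w^i_{h_{ij}^{-1}g}\qquad(g\in\F).
\end{equation}
Consider a term $w^i_{g'}$ on the right, where $g'=h_{ij}^{-1}g$. If $c_z(g')\ne i$, it is the free variable $r_{g'}$. If $c_z(g')=i$, it is the pivot $t_{g'}$, and $\ell_z(g')=\ell_z(g)-1$ by Claim 1. Thus (\ref{eqn:triangular}) expresses each pivot in terms of $u$, $r$ and pivots of smaller height. By induction on the height, it has exactly one solution $t$ for each $(u,r)\in V^2$.
\end{proof}

\begin{remark}\label{rem:shared}
Let $Y=\{(w^0,w^1):p_0w^0+p_1w^1=0\}$, with Haar measure. The maps $r_z$ conjugate $Y\times Z$ to $V\times Z$ over $Z$. On the other hand, $\varphi_0=w^0_e$ is a non-trivial character of $Y$, so $\varphi_0$, $\varphi_1=w^1_e$ and $\varphi_2=0$ violate (\ref{eqn:expand}). That inequality is a closed condition on the joint law of finitely many translates of the $\varphi_i$. Hence $Y$ is not weakly contained in a Bernoulli shift. It also follows that the Markov chain $V\times Z$ is not expanding, so being expanding is not an OE invariant.
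\end{remark}

\section{The examples}\label{sec:examples}

Let $\cM$ be the group of measurable functions $V\to\Z_2$ modulo null sets. It is Polish for the metric $|f+f'|$. Let $\bff=(f_n)\in\cM^\N$ and fix Borel representatives of the $f_n$.

\begin{defn}
Let $X_\bff$ be the set of all $(v,x,y)\in V\times V^\N\times V^\N$ such that
\begin{equation}\label{eqn:X}
x_n=p_0x_{n+1}+p_1y_n+p_2\hat f_n(v)\quad\text{for all }n\in\N.
\end{equation}
For fixed $v$ the set of solutions $(x,y)$ is non-empty, by the last sentence of Proposition \ref{prop:markov}. It is therefore a coset of the compact group of solutions to the homogeneous system. Give $X_\bff$ the measure under which $v$ is Haar distributed and $(x,y)$ is uniform on this coset. The diagonal shift action of $\F$ preserves this measure.
\end{defn}

\begin{lem}\label{lem:limit}
The action $X_\bff$ is an inverse limit of Bernoulli shifts with finite base spaces. It is mixing and essentially free.
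\end{lem}

\begin{proof}
Fix $v$ and $n$. The affine map $(x,y)\mapsto(x_n,y_0,\ldots,y_{n-1})$ sends the coset of solutions onto $V^{n+1}$. Indeed, (\ref{eqn:X}) defines $x_{n-1},\ldots,x_0$ from these data, and the remaining equations can be solved one after another. So $(v,x_n,y_0,\ldots,y_{n-1})$ is a Bernoulli factor of $X_\bff$ with base $\Z_2^{n+2}$. These factors increase with $n$ by (\ref{eqn:X}), and together they determine the point. Mixing passes to inverse limits, and essential freeness passes to extensions.
\end{proof}

\begin{lem}\label{lem:product}
Let $Z$ be the chain of Proposition \ref{prop:markov}. Then $X_\bff\times Z$ is conjugate to $(\Z_2^\N)^\F\times Z$ by a map that fixes the $Z$-coordinate. Consequently $X_\bff\times Z$ is OE to a Bernoulli shift over $\F$.
\end{lem}

\begin{proof}
Consider the equivariant map
$$(v,x,y,z)\longmapsto(v,x_0,r_0,r_1,\ldots,z),\qquad r_n=r_z(x_{n+1},y_n).$$
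For a.e. $z$ it is inverted by the recursion
$$(x_{n+1},y_n)=\Psi_z^{-1}\big(x_n+p_2\hat f_n(v),\ r_n\big).$$
For fixed $(v,z)$ it is thus an affine homeomorphism from the coset of solutions onto $V\times V^\N$. So it carries the uniform measure to Haar measure. This proves the first statement.

It follows that $X_\bff\times Z$ is conjugate to $(V\times Z)\times(\Z_2^\N)^\F$. The action $V\times Z$ is an essentially free, properly ergodic, countable-state Markov chain. By Theorem \ref{thm:bowen} it is OE to $V$. By the fact recalled after that theorem, $X_\bff\times Z$ is OE to the Bernoulli shift $V\times(\Z_2^\N)^\F$.
\end{proof}

The next lemma is needed only for the non-classification statement.

\begin{lem}\label{lem:summable}
If $\sum_n11^n|f_n+f_n'|<\infty$, then $X_\bff$ and $X_{\bff'}$ are conjugate.
\end{lem}

\begin{proof}
Let $d_n=f_n+f_n'$ and set
$$u_n(v)=\sum_{m\ge n}p_0^{m-n}p_2\hat d_m(v).$$
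A given coordinate of the $m$-th term is non-zero with probability at most $11^{m-n+1}|d_m|$. By the Borel--Cantelli Lemma the series converges in $V$ for a.e. $v$. The maps $u_n$ are equivariant and satisfy $u_n=p_0u_{n+1}+p_2\hat d_n$. Hence $(v,x,y)\mapsto(v,x+u(v),y)$ translates the coset of solutions for $\bff$ onto the one for $\bff'$. It is the required conjugacy.
\end{proof}

\section{Rigidity of the examples}\label{sec:rigidity}

We regard $v$ as a map $X_\bff\to V$. Let $\alpha:X_\bff\to\Z_2$ be the single bit $\alpha(v,x,y)=(x_0)_e$.

\begin{lem}\label{lem:compare}
Let $\F\cc\Omega$ be expanding. Let $\pi:\Omega\to X_\bff$ be a factor map and let $\pi':\Omega\to X_{\bff'}$ be any measurable map. Suppose that, on a set of measure at least $1-\eps$,
\begin{equation}\label{eqn:close}
\alpha(\pi'\omega)=\alpha(\pi\omega)\quad\text{and}\quad\pi'(h^{-1}\omega)=h^{-1}\pi'(\omega)\ \text{ for all }h\in\cH.
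\end{equation}
Then $\|f_n\circ v\circ\pi+f_n'\circ v\circ\pi'\|\le\eps$ for all $n$.
\end{lem}

\begin{proof}
Write $\pi\omega=(v,x,y)$ and $\pi'\omega=(v',x',y')$, and define
$$\alpha_n(\omega)=(x_n+x_n')_e,\qquad\beta_n(\omega)=(y_n+y_n')_e,\qquad\gamma_n(\omega)=f_n(v)+f_n'(v').$$
Suppose $\omega$ satisfies (\ref{eqn:close}). Then $\alpha_0(\omega)=0$. Adding the $e$-coordinates of the equations (\ref{eqn:X}) for $\pi\omega$ and $\pi'\omega$ gives
$$\alpha_n(\omega)=(p_0\alpha_{n+1}+p_1\beta_n+p_2\gamma_n)(\omega)$$
for every $n$. Now apply Lemma \ref{lem:lock}.
\end{proof}

\subsection{Comparison with Bernoulli shifts}

\begin{defn}
A {\bf character} of $V$ is a function $v\mapsto\sum_{g\in E}v_g$ with $E\subset\F$ finite. A sequence $\bff$ is {\bf rich} if the closure of $\{f_n:n\in\N\}$ in $\cM$ contains every character.
\end{defn}

\begin{prop}\label{prop:notB}
If $\bff$ is rich, then $X_\bff$ is not SOE to a Bernoulli shift over any countable group.
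\end{prop}

\begin{proof}
Write $(X,\mu)$ for $X_\bff$, and suppose it is SOE to $\La\cc K^\La$. Then $\La$ is infinite, so its action is essentially free. By ergodicity, $X$ can be cut into finitely many pieces, say $m$, each of which can be moved injectively along orbits into the domain of the stable orbit equivalence. So we may identify $X$ with a subset of $K^\La\times\{1,\ldots,m\}$ in such a way that
\begin{itemize}
\item $\mu$ is $\tau^{-1}$ times the restriction of (product measure) $\times$ (counting measure), for some $\tau>0$;
\item for $\xi=(k,i)\in X$ and $g\in\F$ we have $g\xi=(\sigma(g,\xi)k,\ d(g,\xi))$, where $\sigma:\F\times X\to\La$ is a cocycle and $d(g,\xi)\in\{1,\ldots,m\}$.
\end{itemize}

Fix an isomorphism of probability spaces $K\times[0,1]\cong\Z_2^\N$. It identifies $W=\Z_2^{\La\times\N}$ with $K^\La\times[0,1]^\La$. Let $\tilde X\subset W\times\{1,\ldots,m\}$ be the preimage of $X$, and let $\rho:\tilde X\to X$ be the projection. Set
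$$\Omega=\tilde X\times W\times[0,1]^{\La\times\N}=X\times L^\La,\qquad\text{where }L=[0,1]\times\Z_2^\N\times[0,1]^\N.$$
Let $\PP$ be the product probability measure on $X\times L^\La$, and let $\F$ act by $g(\xi,l)=(g\xi,\sigma(g,\xi)l)$. In the coordinates $\omega=(w,i,w',u)$, this action is
\begin{equation}\label{eqn:skew}
g(w,i,w',u)=(\sigma w,\ d,\ \sigma w',\ \sigma u),
\end{equation}
with $\sigma$ and $d$ evaluated at $(g,\rho(w,i))$.

\medskip
\noindent{\bf Claim 1}. The action $\F\cc\Omega$ is expanding.

\begin{proof}
The action $X\times(L^\La)^\F$ is an inverse limit of Bernoulli shifts by Lemma \ref{lem:limit}. By Proposition \ref{prop:expand}, it suffices to show that $\Omega$ is a factor of it.

Enumerate $\La\times\{1,\ldots,m\}$. Given $\xi=(k,i)\in X$ and $\lambda\in\La$, let $(\gamma,j)$ be the first pair such that $(\gamma\lambda k,j)\in\F\xi$. Such a pair exists, because $(\lambda^{-1},i)$ is one. Let $g\in\F$ be the element with $g\xi=(\gamma\lambda k,j)$. Denote these by $\gamma(\xi,\lambda)$ and $g(\xi,\lambda)$. Since $\gamma\lambda=\sigma(g,\xi)$, the map $\lambda\mapsto(g(\xi,\lambda),\gamma(\xi,\lambda))$ is injective. Therefore
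$$(\xi,q)\longmapsto(\xi,l),\qquad l_\lambda=q_{g(\xi,\lambda)}\big(\gamma(\xi,\lambda)\big),$$
is a measure-preserving map from $X\times(L^\La)^\F$ to $X\times L^\La$. If $h\in\F$ and $\sigma=\sigma(h,\xi)$, then the definitions give
$$\gamma(h\xi,\lambda)=\gamma(\xi,\lambda\sigma),\qquad g(h\xi,\lambda)\,h=g(\xi,\lambda\sigma).$$
So $(h\xi,hq)$ is sent to $(h\xi,\sigma l)$, and the map is equivariant.
\end{proof}

Let $N_t=N_t(w,w',u)\in W$ be the noise of \S\ref{sec:noise}, applied to the individual bits. It commutes with the action of $\La$. Define $\pi,\pi_t:\Omega\to X$ by
$$\pi(\omega)=\rho(w,i),\qquad\pi_t(\omega)=\rho(N_t,i).$$
If $(N_t,i)\notin\tilde X$, let $\pi_t(\omega)$ be some fixed element of $X$. The map $\pi$ is a factor map.

\medskip
\noindent{\bf Claim 2}. For some $t>0$ there is a set $G\subset\Omega$ with $\PP(G)\ge1-\eps$ on which $(N_t,i)\in\tilde X$ and (\ref{eqn:close}) holds with $\pi'=\pi_t$.

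\begin{proof}
Define a countable-valued function $\theta$ on $W\times\{1,\ldots,m\}$ as follows. Off $\tilde X$ it equals a special symbol. On $\tilde X$ it lists $\alpha(\xi)$ and the pairs $(\sigma(h^{-1},\xi),d(h^{-1},\xi))$ for $h\in\cH$, where $\xi=\rho(w,i)$. Let $G$ be the set of $\omega\in\Omega$ with $\theta(N_t,i)=\theta(w,i)$. By (\ref{eqn:cont}), $\PP(G)\ge1-\eps$ for small $t>0$.

Let $\omega\in G$. Then $(N_t,i)\in\tilde X$ and $\alpha(\pi_t\omega)=\alpha(\pi\omega)$. For $h\in\cH$, the element $h^{-1}$ has the same data $(\sigma,d)$ at $\pi\omega$ and at $\pi_t\omega$. By (\ref{eqn:skew}),
$$\pi_t(h^{-1}\omega)=\rho(\sigma N_t,d)=h^{-1}\pi_t(\omega).\qedhere$$
\end{proof}

Fix such a $t$ and let $\Delta=v\circ\pi+v\circ\pi_t:\Omega\to V$.

\medskip
\noindent{\bf Claim 3}. For each finite $E\subset\F$ there is $\zeta\in\Z_2^E$ with $\PP(G\cap\{\Delta|_E=\zeta\})\ge1/2$.

\begin{proof}
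By Claims 1 and 2 and Lemma \ref{lem:compare},
$$\|f_n\circ v\circ\pi+f_n\circ v\circ\pi_t\|\le\eps\quad\text{for all }n.$$
Since the noise preserves the measure on $W$, we have $\PP(G\cap\pi_t^{-1}B)\le\mu(B)$ for measurable $B\subset X$. Hence every character $\chi$ satisfies $\|\chi\circ\Delta\|\le2\eps+2|\chi+f_n|$ for all $n$. As $\bff$ is rich, $\|\chi\circ\Delta\|\le2\eps$. So all Fourier coefficients of the law of $\Delta|_E$ have modulus at least $1-4\eps$. By Parseval's identity,
$$\max_\zeta\PP(\Delta|_E=\zeta)\ge\sum_\zeta\PP(\Delta|_E=\zeta)^2\ge(1-4\eps)^2\ge\tfrac12+\eps.\qedhere$$
\end{proof}

To finish, for $\eta\in\Z_2^E$ let $W_{i,\eta}$ be the set of $w\in W$ such that $(w,i)\in\tilde X$ and $v(\rho(w,i))|_E=\eta$. Since $v$ is Haar distributed, this set has measure at most $\tau2^{-|E|}$. If $\omega\in G$ and $\Delta|_E=\zeta$, then $w\in W_{i,\eta}$ and $N_t\in W_{i,\eta+\zeta}$ for some $\eta$. Summing (\ref{eqn:hyper}) over $i$ and $\eta$ gives
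$$\PP\big(G\cap\{\Delta|_E=\zeta\}\big)\le\tau^{-1}\,m\,2^{|E|}\,\big(\tau2^{-|E|}\big)^{2/(2-t)}.$$
Because $t>0$, the right side tends to $0$ as $|E|\to\infty$. This contradicts Claim 3.
\end{proof}

\begin{remark}\label{rem:more}
The proof used only that $\F$-orbits are {\em contained} in classes of the amplified Bernoulli relation. So the orbit relation of $X_\bff$ is not a subrelation of any such amplification. Also, $X_\bff$ is not a factor of a Bernoulli shift over $\F$. Otherwise there would be a factor map $\rho:\Z_2^{\F\times\N}\to X_\bff$, and the last two steps of the proof would apply to $\pi=\rho\circ N_0$ and $\pi_t=\rho\circ N_t$.
\end{remark}

\subsection{Comparison with each other}

\begin{prop}\label{prop:separable}
Let $\cC\subset\cM^\N$ be such that the actions $X_\bff$, $\bff\in\cC$, are pairwise SOE. Then $\cC$ can be partitioned into countably many sets so that any $\bff,\bff'$ in the same set satisfy
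\begin{equation}\label{eqn:norms}
\sup_n\big|\,\|f_n\|-\|f_n'\|\,\big|\le\eps.
\end{equation}
In particular, $\cC$ is meager.
\end{prop}

\begin{proof}
By Gaboriau's theorems \cite{Ga}, the restriction of a free ergodic action of $\F$ to a set of measure $s$ has normalized cost $1+(|S|-1)/s$. So a stable orbit equivalence between two such actions matches sets of equal measure. By ergodicity it then extends to an orbit equivalence.

Hence there are a single pmp equivalence relation $\cR$ on a space $(\Omega,\mu)$ and isomorphisms $\pi_\bff:\Omega\to X_\bff$ that take $\cR$-classes onto orbits, for all $\bff\in\cC$. The transformations $T_\bff(g)=\pi_\bff^{-1}g\pi_\bff$ belong to the full group of $\cR$. The full group is separable for the metric $\mu(T\ne T')$, and the $\Z_2$-valued functions on $\Omega$ are separable for $|\cdot|$. So $\cC$ has a countable partition such that any $\bff,\bff'$ in the same part satisfy
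$$|\alpha\circ\pi_\bff+\alpha\circ\pi_{\bff'}|+\sum_{h\in\cH}\mu\big(T_\bff(h^{-1})\ne T_{\bff'}(h^{-1})\big)\le\eps.$$
The action $T_\bff$ is expanding by Lemma \ref{lem:limit} and Proposition \ref{prop:expand}. Apply Lemma \ref{lem:compare} to it, with $\pi=\pi_\bff$ and $\pi'=\pi_{\bff'}$. Both $v\circ\pi$ and $v\circ\pi'$ are Haar distributed, so the triangle inequality gives (\ref{eqn:norms}).

For fixed $\bff$, the set of $\bff'$ satisfying (\ref{eqn:norms}) is closed. It has empty interior, since it constrains every coordinate. Thus $\cC$ is meager.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be the chain of Proposition \ref{prop:markov}, and let $X=X_\bff$ for any rich $\bff$. Lemma \ref{lem:limit} gives mixing, essential freeness and item (2). Lemma \ref{lem:product} shows that $X\times Z$ is OE to a Bernoulli shift over $\F$, and hence to all of them. Since $X$ is essentially free, the projection $X\times Z\to X$ is bijective on almost every orbit. This gives item (1). Item (3) follows from Lemmas \ref{lem:product} and \ref{lem:cpe}. Item (4) is Proposition \ref{prop:notB}.
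\end{proof}

For Theorem \ref{thm:many} we recall Hjorth's theorem. Let a Polish group $G$ act continuously on a Polish space $P$. Given $p\in P$ and open neighborhoods $U$ of $p$ and $O$ of the identity, the {\bf local orbit} of $p$ consists of the points reachable from $p$ by finitely many moves by elements of $O$ without leaving $U$. The action is {\bf turbulent} if all orbits are dense and meager and all local orbits are somewhere dense. Suppose this holds, and suppose a Baire measurable map from $P$ to the structures on $\N$ in a countable language sends each orbit into one isomorphism class. Then it sends a comeager set into one isomorphism class \cite[Theorem 3.18]{Hj}.

\begin{proof}[Proof of Theorem \ref{thm:many}]
Enumerate the characters of $V$ as $\chi_0,\chi_1,\ldots$. For $B\subset\N$ define $\bff^B$ by
$$f^B_{2n}=\chi_n,\qquad f^B_{2n+1}(v)=\begin{cases}v_e&\text{if }n\in B,\\0&\text{if }n\notin B.\end{cases}$$
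Each $\bff^B$ is rich. The equations (\ref{eqn:X}) are linear and continuous in this case, so $X_{\bff^B}$ is a compact abelian group with its Haar measure, and $\F$ acts by automorphisms. If $B\ne B'$, then $\bff^B$ and $\bff^{B'}$ violate (\ref{eqn:norms}). By Proposition \ref{prop:separable}, each SOE class contains $X_{\bff^B}$ for only countably many $B$. So there are continuum many classes.

Now let $\cD\subset\cM^\N$ be the set of sequences that are dense in $\cM$. It is a dense $G_\delta$ set consisting of rich sequences. The precise non-classification statement is the following: {\em there is no Baire measurable assignment of countable structures to the elements of $\cD$ under which $\bff$ and $\bff'$ receive isomorphic structures exactly when $X_\bff$ and $X_{\bff'}$ are OE, and the same holds for SOE.}

Let $G$ be the group of all $(d_n)\in\cM^\N$ with $\sum_n11^n|d_n|<\infty$. It is Polish for this norm and acts continuously on $\cM^\N$ by translation. The action preserves $\cD$, because $|d_n|\to0$ and $\cM$ has no isolated points. By Lemma \ref{lem:summable}, parameters in the same orbit define conjugate actions.

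We check that the action is turbulent. Its orbits are meager by Proposition \ref{prop:separable}, and dense because $G$ contains the finitely supported sequences. Consider a basic neighborhood
$$U=\{\bff':|f_n+f_n'|<r\text{ for }n<N\}$$
of $\bff$. Suppose $\bff'\in U$ differs from $\bff$ in finitely many coordinates. Cut each set $\{f_n\ne f_n'\}$ into finitely many pieces of very small measure, and change $f_n$ on one piece at a time. This leads from $\bff$ to $\bff'$ inside $U$ by arbitrarily small elements of $G$. So every local orbit of $\bff$ in $U$ is dense in $U$.

Suppose an assignment as above exists, and extend it by a constant off $\cD$. By Hjorth's theorem, a comeager set of parameters defines pairwise SOE actions. This contradicts Proposition \ref{prop:separable}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vn}]
The crossed product of an essentially free action depends only on its orbit relation. So by Theorem \ref{thm:bowen}, every Bernoulli shift over $\F$ has crossed product isomorphic to $M$. Let $M_B=L^\infty(X_{\bff^B})\rtimes\F$. It is a subfactor of $L^\infty(X_{\bff^B}\times Z)\rtimes\F$, which is isomorphic to $M$ by Lemma \ref{lem:product}. By Lemma \ref{lem:limit}, $M_B$ is generated by an increasing sequence of copies of $M$. Popa and Vaes proved that the crossed product of a free ergodic pmp action of $\F$ has a unique Cartan subalgebra up to unitary conjugacy \cite{PV}. So if $M_B$ and $M_{B'}$ are stably isomorphic, then the two actions are SOE. The corollary now follows from the first part of the proof of Theorem \ref{thm:many}.
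\end{proof}

\end{document}
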